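\documentclass[12pt]{amsart}
\usepackage{amsmath, amssymb, a4wide, enumerate}

\title[Rigidity of codimension one Anosov flows]{The critical regularity in Verjovsky's conjecture on codimension one Anosov flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}[proposition]{Definition}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}

\newcommand{\R}{{\bf R}}
\newcommand{\Sp}{{\bf S}}
\newcommand{\Hy}{{\bf H}}
\newcommand{\tM}{\widetilde{M}}
\newcommand{\claim}[2]{\vspace{0.2cm}\noindent{\bf Claim #1 --} \textit{#2}\vspace{0.1cm}}

\begin{document}

\begin{abstract}
We prove that a codimension one Anosov flow in dimension \(n\geq 4\) has a global cross-section as soon as its codimension one foliation is transversely \(C^{1+\alpha}\) with \(\alpha>1/(n-2)\). At the exponent \(1/(n-2)\), the flows without cross-section are exactly those defined by an equivariant sphere-filling curve of a uniform lattice in \(\mathrm{Isom}(\Hy^{n-1})\).
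\end{abstract}

\maketitle

\section{Introduction}

An Anosov flow has codimension one when one of its strong bundles, say the unstable one, is a line bundle. Verjovsky conjectured that in dimension \(n\geq 4\) such a flow has a global cross-section, and hence comes from an automorphism of a torus. This is known under algebraic assumptions on the fundamental group \cite{Plante}, and for volume preserving flows with very regular invariant bundles: Ghys \cite{Ghys1} treated the case where the codimension one foliation is \(C^2\), and Simi\'c \cite{Simic} the case where it is \(C^{1+\alpha}\) for every \(\alpha<1\). Recently, Fenley, Mann and Potrie \cite{FMP} found counterexamples in dimension \(4\). The foliation is always transversely \(C^{1+\alpha}\) for some \(\alpha>0\), so one is left with the problem of locating the regularity at which the conjecture becomes true, and of describing the flows that occur there. In dimension \(3\) the model answer is a theorem of Ghys \cite{Ghys2}: a \(C^2\) foliation only occurs for suspensions and geodesic flows, up to finite coverings and orbit equivalence.

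We give the corresponding classification in every dimension \(n\geq 4\), with no assumption on invariant volumes or on the manifold. The critical exponent is \(1/(n-2)\). Our main result (Corollary \ref{c: classification}) says that \emph{if the foliation is transversely \(C^{1+\alpha}\) with \(\alpha>1/(n-2)\), then the flow has a global cross-section, and that a flow without cross-section has a transversely \(C^{1+1/(n-2)}\) foliation if and only if it is of Cannon--Thurston type.} A flow of this type is built from a uniform lattice in \(\mathrm{Isom}(\Hy^{n-1})\) acting on the circle and an equivariant curve filling the sphere at infinity (Definition \ref{d: CT}). Regularity refers to a transverse atlas in which the flow is expanding (Definition \ref{d: expanding}). Such an atlas exists when the foliation is \(C^{1+\alpha}\) in the usual sense.

The flows of \cite{FMP} are of Cannon--Thurston type, so the exponent is optimal for \(n=4\). We do not address the existence of such flows for \(n\geq5\), and we do not classify the flows whose foliation is less regular.

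The method comes from Deroin's work \cite{Deroin} on expanding groups of analytic circle diffeomorphisms. There, bounded distortion along lines of expansion is played against local discreteness in order to recover the boundary of the group from the one dimensional dynamics. Here the lines of expansion are the orbits of the flow. We show that local discreteness is automatic in the absence of a cross-section, and that it allows one to recover the strong stable leaves from the distortion of the holonomy. This gives a metric of Hausdorff dimension at most \(1/\alpha\) on a copy of \(\R^{n-2}\). In the equality case we follow the route of Bonk and Kleiner \cite{BK} and of Sullivan and Tukia \cite{Sullivan, Tukia}.

\vspace{0.4cm}

{\bf Organisation of the paper.} Section \ref{s: preliminaries} collects classical facts. Sections \ref{s: expanding} and \ref{s: distortion} introduce the derivative cocycle and the affine charts attached to lines of expansion. Local discreteness is studied in section \ref{s: discreteness}, and section \ref{s: convergence} contains a counting estimate. These are combined in section \ref{s: dimension} to treat the exponents above the critical one. The critical case occupies sections \ref{s: Mobius} and \ref{s: rigidity}.

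\section{Index of notations}

The letters \(C,c\) stand for positive constants that depend only on the flow and its transverse structure, and \(A\asymp B\) means \(cB\leq A\leq CB\).

\begin{itemize}
\item \(\varphi_t\) Anosov flow on \(M\); \(n=\dim M\), \(m=n-2\)
\item \(G\) fundamental group of \(M\), acting on the universal cover \(\tM\)
\item \(\ell:\tM\to L\) projection to the space of stable leaves
\item \(I_p\subset L\) projection of the unstable leaf of \(p\)
\item \(d\) distance along stable leaves
\item \(|\cdot|_p\) norm on \(T_{\ell(p)}L\), and \(\psi_t\) the time change defined by \eqref{eq: cocycle}
\item \(H(p)\) horosphere through \(p\)
\item \(h_p:I_p\to\R\) affine chart, and \(U_s\) the translation flow defined by \eqref{eq: U}
\item \(\rho\) and \(\Delta\) the gauge \eqref{eq: rho} and the distance \eqref{eq: Delta} on horospheres
\item \(\Omega\) equivariant map to the sphere \(\Sp^m=\partial\Hy^{m+1}\)
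\end{itemize}

\section{Preliminaries on codimension one Anosov flows}\label{s: preliminaries}

Let \(\varphi_t\) be a smooth Anosov flow on a closed connected manifold \(M\) of dimension \(n=m+2\geq4\), with a strong unstable bundle of rank one. We work in \(\tM\), with a Riemannian metric lifted from \(M\). Stable and unstable leaves are the weak ones unless otherwise stated. The following facts are classical \cite{Verjovsky}.

\begin{enumerate}[(V1)]
\item Every stable leaf and every unstable leaf has a dense image in \(M\).
\item A curve of \(\tM\) transverse to the stable foliation meets each stable leaf at most once. In particular, a stable leaf meets a foliation box in at most one plaque.
\item The orbits contained in a leaf are parametrized by any of its strong leaves. Strong stable leaves are homeomorphic to \(\R^m\). A non trivial element of \(G\) that preserves a stable leaf preserves one of its orbits.
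\end{enumerate}

The space \(L\) of stable leaves is thus a simply connected one dimensional manifold, possibly non Hausdorff, which we orient. The projection \(\ell\) maps the strong unstable line of \(p\) homeomorphically onto an open interval \(I_p\). Lifting paths to nearby leaves and using (V2), one also gets:

\begin{enumerate}
\item[(V4)] The leafwise distance \(d(p,q)\) is continuous on \(\{(p,q) : \ell(p)=\ell(q)\}\), and the sets \(\{d\leq R\}\) are compact modulo \(G\).
\end{enumerate}

If the flow has a {\bf global cross-section}, it is orbit equivalent to the suspension of a hyperbolic automorphism of a torus \cite{Franks, Newhouse}. Cross-sections will be produced by the following criterion.

\begin{lemma}[Schwartzman \cite{Schwartzman}]\label{l: section}
Let \(u:\tM\to\R\) be continuous and strictly increasing along orbits, with \(u\circ g-u\) constant for every \(g\in G\). Then the flow has a global cross-section.
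\end{lemma}

\begin{proof}
By compactness, \(u\circ\varphi_1-u\geq c\). Approximate \(u\) uniformly by a smooth function \(u'\) with the same periods. The differential of \(\int_0^1u'\circ\varphi_t\,dt\) is a closed form on \(M\), positive on the flow. A nearby closed form with rational periods defines a fibration over the circle transverse to the flow.
\end{proof}

\begin{definition}\label{d: CT}
The flow is of {\bf\em Cannon--Thurston type} if there are a uniform lattice \(\Gamma\subset\mathrm{Isom}(\Hy^{m+1})\), an action of \(\Gamma\) on \(\Sp^1\) for which the diagonal action on \(\Sp^1\times\Hy^{m+1}\) is free, a continuous equivariant surjection \(\Omega:\Sp^1\to\Sp^m\), and a homeomorphism
\[ M\simeq(\Sp^1\times\Hy^{m+1})/\Gamma \]
under which the stable leaves are the images of the slices \(\{x\}\times\Hy^{m+1}\), and the orbits in such a slice are the geodesics directed towards \(\Omega(x)\).
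\end{definition}

\section{Expanding property and derivative cocycle}\label{s: expanding}

Let \(0<\alpha\leq1\). A {\bf transverse structure of class \(C^{1+\alpha}\)} is a \(C^{1+\alpha}\) atlas on \(L\) in which \(G\) acts by \(C^{1+\alpha}\) diffeomorphisms. A partition of unity provides a continuous \(G\)-invariant family of norms \(|\cdot|_p\) on the lines \(T_{\ell(p)}L\), \(p\in\tM\).

\begin{definition}\label{d: expanding}
The transverse structure is {\bf\em expanding} if there is \(T>0\) such that \(|v|_{\varphi_Tp}>|v|_p\) for every \(p\in\tM\) and every non zero \(v\in T_{\ell(p)}L\).
\end{definition}

\begin{remark}
This depends neither on the norms nor on the parametrization of the orbits. If the stable foliation is \(C^{1+\alpha}\) in \(M\), its smooth transversals define an expanding structure.
\end{remark}

Until Proposition \ref{p: converse}, we fix an expanding structure of class \(C^{1+\alpha}\). Replace \(\log|v|_p\) by \(\frac1T\int_0^T\log|v|_{\varphi_tp}\,dt\). The derivative of this function along the flow is then continuous and positive, so there is a continuous time change \(\psi_t\) of \(\varphi_t\), commuting with \(G\), such that
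\begin{equation}\label{eq: cocycle} |v|_{\psi_tp}=e^t|v|_p. \end{equation}
The orbits of \(\psi_t\) are our {\bf lines of expansion}. If \(g\neq1\) fixes \(x\in L\), then \(gp=\psi_tp\) for some \(p\) in the leaf \(x\) and some \(t\neq0\), and \(|Dg(x)|=e^{-t}\). Denoting by \(T_0\) the shortest period of \(\psi_t\) in \(M\), we get
\begin{equation}\label{eq: gap} \big|\log|Dg(x)|\big|\geq T_0\quad\text{whenever } g\neq1 \text{ and } gx=x. \end{equation}

The {\bf horosphere} through \(p\) is the set \(H(p)\) of points \(q\) with \(\ell(q)=\ell(p)\) and \(|\cdot|_q=|\cdot|_p\). It meets each orbit of the stable leaf once, so it is homeomorphic to \(\R^m\). The horospheres are permuted by \(G\) and by \(\psi_t\).

\begin{lemma}\label{l: contraction}
Fix \(R>0\). For \(d(p,q)\leq R\) and \(t\geq0\), the distance \(d(\psi_tp,\psi_tq)\) is uniformly bounded. If moreover \(q\in H(p)\), it tends to \(0\) uniformly as \(t\to+\infty\).
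\end{lemma}

\begin{proof}
By the Anosov property, there is \(t'\) such that \(d(\psi_tp,\psi_{t'}q)\) is bounded and tends to \(0\) uniformly as \(t\to+\infty\). The ratio of the norms at these two points, which equals \(e^{t'-t}|\cdot|_q/|\cdot|_p\), is then bounded above and below and tends to \(1\). So \(t'-t\) is bounded, and tends to \(0\) if \(q\in H(p)\).
\end{proof}

In the spirit of \cite{Hamenstadt}, for distinct points of a horosphere we set
\begin{equation}\label{eq: rho} \rho(p,q):=\exp\max\{t\ :\ d(\psi_tp,\psi_tq)\geq1\}, \end{equation}
and \(\rho(p,p)=0\). By Lemma \ref{l: contraction}, the set in \eqref{eq: rho} is non empty and bounded above. We have \(\rho(\psi_tp,\psi_tq)=e^{-t}\rho(p,q)\), and \(\rho=1\) implies \(d=1\). The same lemma, with the uniform continuity of \(\psi_t\) for bounded \(t\), shows that along a sequence of pairs \(\rho\) is bounded if and only if \(d\) is, and \(\rho\) tends to \(0\) if and only if \(d\) does.

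\section{Bounded distortion along lines of expansion}\label{s: distortion}

The next lemma is the classical linearization of one dimensional unstable leaves, see e.g. \cite{Ghys2}, written in the space \(L\).

\begin{lemma}\label{l: charts}
There are increasing \(C^{1+\alpha}\) diffeomorphisms \(h_p:I_p\to\R\), \(p\in\tM\), with \(h_p(\ell(p))=0\) and \(|Dh_p(v)|=|v|_p\) on \(T_{\ell(p)}L\), such that:
\begin{enumerate}[(i)]
\item \(h_{\psi_tp}=e^th_p\), and \(h_{gp}\circ g=\pm h_p\) for \(g\in G\);
\item \(h_q\circ h_p^{-1}\) is affine if \(p\) and \(q\) lie on the same unstable leaf;
\item \(h_q\circ h_p^{-1}\) tends to the identity in the \(C^1\) topology on compact subsets of \(\R\) as \(q\to p\);
\item there is \(r>0\) such that, if \(q\in H(p)\) and \(d(p,q)\leq1\), the map \(h_q\circ h_p^{-1}\) is defined on \([-r,r]\), where it satisfies \(|\log D(h_q\circ h_p^{-1})(s)|\leq C|s|^\alpha\).
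\end{enumerate}
\end{lemma}

\begin{proof}
Fix \(R\geq1\) with \(d(p,\psi_tp)\leq R\) for \(|t|\leq1\). Using finitely many foliation boxes and their translates, choose for each \(p\) a chart of \(L\) around \(\ell(p)\). Compose it with an affine map to get an increasing chart \(\kappa_p\) normalized as in the statement. By compactness there is \(r>0\) such that, if \(d(p,q)\leq R\) or if \(p\) and \(q\) are \(r\)-close in \(\tM\), the map \(\kappa_q\circ\kappa_p^{-1}\) is defined on \([-r,r]\) and
\begin{equation}\label{eq: transition} \|\log D(\kappa_q\circ\kappa_p^{-1})\|_{C^\alpha([-r,r])}\leq C. \end{equation}

The map \(f_k=\kappa_{\psi_{-k}p}\circ\kappa_{\psi_{1-k}p}^{-1}\) fixes \(0\) with derivative \(e^{-1}\). After decreasing \(r\), we have \(Df_k\leq e^{-1/2}\) on \([-r,r]\). The \(k\)-th term of the series
\[ \sum_{k\geq1}(1+\log Df_k)\circ f_{k-1}\circ\cdots\circ f_1 \]
then has \(C^\alpha\) norm \(O(e^{-k\alpha/2})\). Hence \(h_p:=\lim e^k\kappa_{\psi_{-k}p}\) exists on \(\kappa_p^{-1}([-r,r])\), and \eqref{eq: transition} holds for the maps \(h_p\), with other constants. This gives (iv). The relation \(h_p=e\,h_{\psi_{-1}p}\) extends \(h_p\) to a diffeomorphism from an open interval onto \(\R\).

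Suppose that \eqref{eq: transition} applies to the pair \((\psi_{-t}p,\psi_{-t'}q)\), for integers \(t,t'\). By rescaling, for \(S\leq re^t\) the map \(h_q\circ h_p^{-1}\) is defined on \([-S,S]\) and
\begin{equation}\label{eq: oscillation} \mathrm{osc}_{[-S,S]}\log D(h_q\circ h_p^{-1})\leq C(Se^{-t})^\alpha. \end{equation}
Taking \(q=\psi_up\) with \(0\leq u\leq 1\) and \(t=t'\to\infty\), we get \(h_{\psi_up}=e^uh_p\). The same reasoning shows that \(h_p\) does not depend on the charts \(\kappa_p\). This proves (i), and \eqref{eq: oscillation} now holds for real \(t,t'\). Property (ii) follows because two orbits of an unstable leaf are asymptotic in the past. Property (iii) follows from the continuity of the norms, since \(t=t'\) can be taken arbitrarily large as \(q\to p\).

Finally, for any \(a>0\), the domain of \(h_p\) is the union of the intervals \(h_q^{-1}([-a,a])\) as \(q\) runs over the orbit of \(p\). Likewise, for any \(b>0\), the interval \(I_p\) is the union of the projections of the strong unstable segments of radius \(b\) centered at these points. By compactness, the intervals of either family are contained in those of the other for suitable \(a,b\). So the domain of \(h_p\) is \(I_p\).
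\end{proof}

Given \(s\in\R\), the unstable leaf of \(p\) contains exactly one point \(U_sp\) such that
\begin{equation}\label{eq: U} h_{U_sp}=h_p-s. \end{equation}
This defines a flow on \(\tM\), continuous by (iii) and the local product structure. It satisfies \(\psi_tU_s=U_{e^ts}\psi_t\) and \(gU_s=U_{\pm s}g\).

\begin{lemma}\label{l: affine}
Suppose that \(h_p\) and \(h_q\) have the same germ at \(\ell(p)\) whenever \(q\in H(p)\). Then the flow has a global cross-section.
\end{lemma}

\begin{proof}
By (i) and (ii), the charts \(h_p\) form a \(G\)-invariant transverse affine structure. Its developing map provides a non vanishing vector field \(v\) on \(L\) that each element of \(G\) multiplies by a constant. Apply Lemma \ref{l: section} to \(u(p)=\log|v|_p\).
\end{proof}

\section{Local discreteness}\label{s: discreteness}

\begin{definition}
The action of \(G\) on \(L\) is {\bf\em locally discrete} if no sequence of non trivial elements converges to the identity in the \(C^1\) topology on an open interval.
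\end{definition}

The first step of the following proof is the rescaling argument of Nakai and Rebelo, in the \(C^1\) form found in \cite[Section 2.2]{DKN}.

\begin{proposition}\label{p: dichotomy}
If the action is not locally discrete, the flow has a global cross-section.
\end{proposition}

\begin{proof}
Let \(Z\) be the set of \(q\in\tM\) such that every translation \(T_s\) of \(\R\) is a \(C^1\) limit, on compact sets, of maps \(h_q\circ g\circ h_q^{-1}\) with \(g\in G\).

\claim{1}{\(Z=\tM\).}

By Lemma \ref{l: charts}, the set \(Z\) is closed, \(G\)-invariant, and saturated by unstable leaves. By (V1) it suffices to find one point in it. Let \(g_k\neq1\) converge to the identity near \(\ell(p)\), and read these maps as \(f_k=h_p\circ g_k\circ h_p^{-1}\) on an interval \([-a,a]\). The numbers \(\varepsilon_k=|f_k(0)|\) and \(\delta_k=\sup|\log Df_k|\) tend to \(0\), and \(\varepsilon_k\neq0\) for large \(k\) by \eqref{eq: gap}. Set
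\[ \tau_k=\sqrt{\varepsilon_k+\delta_k},\qquad e^{t_k}=\tau_k/\varepsilon_k\to\infty,\qquad p_k=\psi_{t_k}p. \]
In the chart \(h_{p_k}\), the map \(g_k\) is defined on \([-ae^{t_k},ae^{t_k}]\) and moves \(0\) by \(\pm\tau_k\), and the logarithm of its derivative is at most \(\tau_k^2\) in modulus. On a bounded interval, its displacement is therefore \(\pm\tau_k+O(\tau_k^2)\). So in this chart its power of order \(\pm\lfloor s/\tau_k\rfloor\) converges to \(T_s\), in the \(C^1\) topology on compact sets. Passing to a subsequence, choose \(\gamma_k\in G\) with \(\gamma_kp_k\to q\). Conjugating by \(\gamma_k\) and using (iii), we obtain \(q\in Z\).

\claim{2}{If \(q\in H(p)\), the map \(f=h_q\circ h_p^{-1}\) is the identity near \(0\).}

For small \(s\), the map \(f^{-1}\circ T_{-f(s)}\circ f\circ T_s\) fixes \(0\) with derivative \(Df(s)\). By Claim 1, it is near \(0\) a \(C^1\) limit of elements of \(G\), read in the chart \(h_p\). If \(Df\) is not identically \(1\) near \(0\), we can choose \(s\) with \(0<|\log Df(s)|<T_0\). Hyperbolic fixed points persist under \(C^1\) perturbation, so some element of \(G\) contradicts \eqref{eq: gap}.

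We conclude with Lemma \ref{l: affine}.
\end{proof}

In the locally discrete case, a line of expansion is determined by its affine chart.

\begin{lemma}\label{l: injective}
Suppose that the action is locally discrete. If \(q\in H(p)\), \(I_q=I_p\) and \(h_q=h_p\), then \(q=p\).
\end{lemma}

\begin{proof}
The points \(p_k=\psi_{-k}p\) and \(q_k=\psi_{-k}q\) have the same chart. Along a subsequence, choose \(a_k,b_k\in G\) with \(a_kp_k\to p_\infty\) and \(b_kq_k\to q_\infty\). The element \(g_k=b_ka_k^{-1}\) satisfies
\[ h_{b_kq_k}\circ g_k\circ h_{a_kp_k}^{-1}=\pm\mathrm{id}, \]
and we may assume that the sign is constant. By (iii), \(h_{q_\infty}\circ g_k\circ h_{p_\infty}^{-1}\) converges to \(\pm\mathrm{id}\) in the \(C^1\) topology on compact sets. By local discreteness, \(g_k\) is eventually equal to a fixed element \(g\), and \(g\ell(p_\infty)=\ell(q_\infty)\). The pair \((a_kp_k,a_kq_k)\) thus converges to \((p_\infty,g^{-1}q_\infty)\), a pair of points on one stable leaf. By (V4), the distance \(d(p_k,q_k)\) is bounded. Hence so is \(\rho(p_k,q_k)=e^k\rho(p,q)\), and \(p=q\).
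\end{proof}

\section{Convergence of lines of expansion}\label{s: convergence}

Two lines of expansion issued from the same plaque are close when they reach the same level of the cocycle. This bounds the number of ways in which a given interval can be contracted by a given factor.

\begin{proposition}\label{p: counting}
Let \(t\geq0\), and let \(q_1,\ldots,q_N\in H(p)\) satisfy \(\rho(p,q_i)\leq1\) and \(\rho(q_i,q_j)\geq e^{-t}\) for \(i\neq j\). Then \(N\leq Ce^t\).
\end{proposition}

\begin{proof}
Fix finitely many pairs \(K\subset V\), where \(V\) is a small open foliation box and \(K\) is compact, such that the translates of the sets \(K\) cover \(\tM\). Each \(\ell(V)\) is identified with a bounded interval by a chart defined on a larger box. Let \(a>0\) be such that \(U_s(K)\subset V\) for \(|s|\leq a\). By Lemma \ref{l: charts}(iv), there is an interval \(J\) around \(\ell(p)\), contained in every \(I_{q_i}\), with
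\[ [-c,c]\subset h_{q_i}(J)\subset[-a,a]. \]
Choose \(g_i\in G\) such that \(q_i':=g_i\psi_{-t}q_i\) lies in one of the sets \(K\). At the cost of a constant factor in \(N\), it is the same set for all \(i\). We have \(h_{q_i'}(g_iJ)=\pm e^{-t}h_{q_i}(J)\), so \(g_iJ\) is a subinterval of \(\ell(V)\) of length at least \(ce^{-t}\). It remains to bound the number of indices \(i\) for which \(g_iJ\) contains a given point \(y=\ell(z)\), with \(z\in V\).

For such an index, set \(s=h_{q_i}(g_i^{-1}y)\) and \(w_i=U_sq_i\). The point
\[ \psi_{-t}(g_iw_i)=U_{\pm se^{-t}}\,q_i' \]
lies in \(V\) and projects to \(y\), so it belongs to the plaque of \(z\). By Lemma \ref{l: contraction}, \(d(g_iw_i,\psi_tz)\leq C\). As \(w_i\) is at bounded distance from \(p\) in \(\tM\), the point \(g_ip\) lies in a ball of bounded radius centered at \(\psi_tz\). This leaves a bounded number of possibilities for \(g_i\). The indices sharing the same \(g_i\) give points \(q_i'\) of a single plaque with \(\rho(q_i',q_j')\geq1\), hence with \(d(q_i',q_j')\geq c\). Their number is bounded as well.
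\end{proof}

\section{The dimension of the horospheres}\label{s: dimension}

Agree that \(|h_p(y)|^{-\alpha}=0\) when \(y\notin I_p\). For \(q\in H(p)\), define
\begin{equation}\label{eq: Delta} \Delta(p,q):=\sup_{y\in L,\ y\neq\ell(p)}\Big|\,|h_p(y)|^{-\alpha}-|h_q(y)|^{-\alpha}\Big|. \end{equation}
This function is symmetric and \(G\)-invariant, it satisfies the triangle inequality, and
\begin{equation}\label{eq: scaling} \Delta(\psi_tp,\psi_tq)=e^{-\alpha t}\Delta(p,q). \end{equation}

\begin{proposition}\label{p: metric}
If the action is locally discrete, then \(\Delta\asymp\rho^\alpha\).
\end{proposition}

\begin{proof}
By \eqref{eq: scaling} we may assume that \(\rho(p,q)=1\), so that \(d(p,q)=1\). If \(s=h_p(y)\) satisfies \(|s|\leq r\), Lemma \ref{l: charts}(iv) gives \(h_q(y)=s\exp O(|s|^\alpha)\), and the difference in \eqref{eq: Delta} is bounded. The same holds if \(|h_q(y)|\leq r\). In the remaining case both terms are at most \(r^{-\alpha}\). So \(\Delta\leq C\).

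By (iii), the function \(p\mapsto|h_p(y)|^{-\alpha}\) is continuous outside the leaf \(y\). This includes the points with \(y\notin I_p\), because for each \(R\) the interval \(h_{p'}^{-1}([-R,R])\) is contained in \(I_p\) when \(p'\) is close to \(p\). Hence \(\Delta\) is lower semi-continuous. It does not vanish on pairs of distinct points, by Lemma \ref{l: injective}. The pairs with \(q\in H(p)\) and \(d(p,q)=1\) form a compact set modulo \(G\), so \(\Delta\geq c\) on them.
\end{proof}

In the locally discrete case, \(\Delta\) is therefore a distance on each horosphere. It induces the usual topology, and its closed balls are compact. By Proposition \ref{p: counting} and \eqref{eq: scaling}, a ball of radius \(R\) contains at most \(C(R/\varepsilon)^{1/\alpha}\) points that are \(\varepsilon\)-separated, for \(\varepsilon\leq R\). Consequently its Hausdorff measure satisfies
\begin{equation}\label{eq: Hausdorff} \mathcal H^{1/\alpha}\big(B_\Delta(p,R)\big)\leq CR^{1/\alpha}. \end{equation}

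\begin{corollary}\label{c: supercritical}
If \(\alpha>1/m\), the flow has a global cross-section.
\end{corollary}

\begin{proof}
Otherwise the action is locally discrete by Proposition \ref{p: dichotomy}, and \eqref{eq: Hausdorff} shows that \(\mathcal H^m(H(p))=0\). But a separable metric space of topological dimension \(m\) has positive \(m\)-dimensional Hausdorff measure, by Szpilrajn's theorem \cite[Chapter VII]{HW}.
\end{proof}

\section{The unstable foliation is transversely M\"obius}\label{s: Mobius}

In this section, \(\alpha=1/m\) and the flow has no global cross-section. In particular the action is locally discrete. Horospheres are endowed with the distance \(\Delta\).

An unstable leaf meets a horosphere at most once. So any two horospheres are related by a {\bf holonomy map}, a homeomorphism between open subsets, possibly empty, that preserves unstable leaves. A {\bf transition} is the composition of an element of \(G\) and a holonomy map.

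\begin{lemma}\label{l: holonomy}
There is a constant \(C\) with the following properties.
\begin{enumerate}[(a)]
\item If a holonomy map sends \(p\) to \(\psi_tU_sp\), then near \(p\) it multiplies distances by \(e^{-t/m}\), up to a factor \(C\).
\item If \(p_k\to p\) and \(R>0\), then for large \(k\) the holonomy map \(\theta_k\) from \(H(p)\) to \(H(p_k)\) is defined and \(C\)-bi-Lipschitz on \(B_\Delta(p,R)\), and so is its inverse on \(B_\Delta(p_k,R)\). Moreover \(\Delta(\theta_kp,p_k)\to0\).
\end{enumerate}
\end{lemma}

\begin{proof}
Let \(q\neq q'\) have images \(\bar q=\psi_tU_sq\) and \(\bar q'=\psi_{t'}U_{s'}q'\), and write \(\rho(q,q')=e^\tau\). Suppose that \(|t-t'|\), \(e^\tau|s|\) and \(e^\tau|s'|\) are less than a small constant. The points
\[ \psi_{\tau-t}\bar q=U_{e^\tau s}\psi_\tau q,\qquad \psi_{\tau-t}\bar q'=\psi_{t'-t}U_{e^\tau s'}\psi_\tau q' \]
lie on one horosphere. They are close to \(\psi_\tau q\) and \(\psi_\tau q'\), whose leafwise distance is \(1\). By (V4) their own leafwise distance lies in \([1/2,2]\), whence \(\rho(\bar q,\bar q')\asymp e^{-t}\rho(q,q')\). This proves (a), since \(s\) and \(t\) depend continuously on \(q\). In (b), the product structure around a compact subset of the stable leaf of \(p\) shows that the maps are defined, with \(s\) and \(t\) tending uniformly to \(0\), and the same estimate applies.
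\end{proof}

\begin{proposition}\label{p: Mobius}
There are uniformly bi-Lipschitz homeomorphisms \(z_H:H\to\R^m\), one for each horosphere, in which every transition is locally a M\"obius transformation.
\end{proposition}

\begin{proof}
We improve the coordinates in four steps.

\claim{1}{Some horosphere is bi-Lipschitz to \(\R^m\).}

The measure \(\mathcal H^m(B_\Delta(p,1))\) is bounded below independently of \(p\). Otherwise it would tend to \(0\) along a sequence \(p_k\to p\), and by Lemma \ref{l: holonomy}(b) a small ball of \(H(p)\) would have measure zero, contradicting Szpilrajn's theorem. With \eqref{eq: scaling} and \eqref{eq: Hausdorff} we get \(\mathcal H^m(B_\Delta(p,R))\asymp R^m\): the horospheres are Ahlfors \(m\)-regular.

Recall that a weak tangent of a metric space is a pointed Gromov--Hausdorff limit of rescaled copies of it. We use the following result of Bonk and Kleiner \cite[Sections 3 and 4]{BK}: \emph{if a complete Ahlfors \(m\)-regular space and all its weak tangents are homeomorphic to \(\R^m\), then one of its weak tangents is bi-Lipschitz to \(\R^m\).} A rescaled horosphere is isometric to a horosphere, by \eqref{eq: scaling}. By Lemma \ref{l: holonomy}(b) and the compactness of \(M\), every weak tangent of a horosphere is thus bi-Lipschitz to a horosphere. The claim follows.

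\claim{2}{Some horosphere has a bi-Lipschitz coordinate in which its transitions to itself are conformal.}

This is the argument of Sullivan and Tukia \cite{Sullivan, Tukia}. Identify the horosphere \(X\) of Claim 1 with \(\R^m\). Its transitions to itself form a countable family, stable under composition up to restriction. By Lemma \ref{l: holonomy}(a) they are uniformly quasiconformal. At almost every point, the pull-backs of the standard conformal structure by these maps form a bounded subset of \(\mathrm{SL}_m(\R)/\mathrm{SO}_m\). Its circumcenter defines a bounded measurable conformal structure \(\mu\), invariant under the transitions. Let \(p_0\) be a point of approximate continuity of \(\mu\). After an affine change of coordinate, \(p_0=0\) and \(\mu(0)\) is standard.

Along a subsequence, choose \(g_k\in G\) with \(g_k\psi_{-k}p_0\to p\). Let \(\theta_k\) be the holonomy map from \(H(p)\) to \(H(g_k\psi_{-k}p_0)\). The maps
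\[ F_k:=e^{k/m}\cdot(\psi_k\circ g_k^{-1}\circ\theta_k) \]
take values in \(X=\R^m\), are uniformly bi-Lipschitz on balls exhausting \(H(p)\), and satisfy \(F_k(p)\to0\). A subsequence converges to a bi-Lipschitz embedding \(F:H(p)\to\R^m\). Its image is open and closed, so \(F\) is onto.

If \(f\) is a transition of \(H(p)\) to itself, then \(F_k\circ f\circ F_k^{-1}\) preserves the structure \(\mu(e^{-k/m}\,\cdot)\), which converges locally in measure to the standard one. These maps are locally uniformly bi-Lipschitz, so their dilatations tend to \(1\) locally in measure. A homeomorphic limit of uniformly quasiconformal maps whose dilatations tend to \(1\) in measure is conformal \cite{Tukia}. Hence \(F\circ f\circ F^{-1}\) is conformal.

\claim{3}{There are uniformly bi-Lipschitz coordinates \(z_H:H\to\R^m\) in which all transitions are conformal.}

On \(g\psi_tH(p)\), take the coordinate \(e^{-t/m}F\circ\psi_{-t}\circ g^{-1}\). By (V1), the union of these horospheres is dense. Approximate a point of any other horosphere \(H\) by points of this union, and transport the coordinates to \(H\) by Lemma \ref{l: holonomy}(b). After normalizing them by translations, we extract a limit \(z_H\) as above. The transitions are locally limits of conformal maps, so they are conformal.

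When \(m\geq3\), Liouville's theorem now gives the proposition. When \(m=2\), we orient the coordinates coherently, so that the holonomy maps are holomorphic, and we use the Schwarzian cocycle in the manner of \cite{Ghys2}.

\claim{4}{If \(m=2\), the Schwarzian derivatives of the holonomy maps vanish.}

Let \(\sigma(p,s)\in{\bf C}\) be the Schwarzian derivative at \(p\) of the holonomy map from \(H(p)\) to \(H(U_sp)\), in the coordinates of Claim 3. In these coordinates, \(\psi_t\) and the elements of \(G\) act as conformal bijections of the plane, hence as similarities. The chain rule and Lemma \ref{l: holonomy}(a) give
\begin{equation}\label{eq: Schwarzian} \sigma(p,s+s')=\sigma(p,s)+\lambda\,\sigma(U_sp,s'),\qquad \sigma(\psi_tp,e^ts')=\lambda'\,\sigma(p,s'), \end{equation}
where \(|\lambda|\asymp1\), \(|\lambda'|\asymp e^t\), and \(\lambda,\lambda'\) do not depend on \(s'\).

For \(|s|\) less than a constant, the holonomy map is defined and univalent on a disc of definite radius, so \(|\sigma(p,s)|\leq C\). The second relation in \eqref{eq: Schwarzian} improves this to \(|\sigma(p,s)|\leq C|s|\). By the first one, the functions \(\sigma(p,\cdot)\) are uniformly Lipschitz.

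For fixed \(y\in L\), the function \(q\mapsto\sigma(q,h_q(y))\) is holomorphic on the open set of \(q\in H(p)\) with \(y\in I_q\). Indeed, it is the Schwarzian derivative of the holonomy map to any horosphere of the leaf \(y\). It follows that \(\sigma\) is continuous on \(H(p)\times\R\). Any sequence \(p_k\to p\) can be written \(p_k=\psi_{t_k}U_{s_k}q_k\), with \(q_k\to p\) in \(H(p)\) and \(s_k,t_k\to0\). By \eqref{eq: Schwarzian}, a subsequence of \(\sigma(p_k,\cdot)\) then converges to a non zero multiple of \(\sigma(p,\cdot)\). Hence the two sets
\[ Z_1=\{p:\sigma(p,\cdot)\text{ is linear}\},\qquad Z_0=\{p:\sigma(p,\cdot)=0\} \]
are closed. They are also \(G\)-invariant and saturated by unstable leaves, so each of them is empty or equal to \(\tM\).

Moving along the flow \(U_s\), choose \(p\) such that \(\sigma(p,\cdot)\) is differentiable at \(0\). By \eqref{eq: Schwarzian}, on compact sets \(\sigma(\psi_tp,\cdot)\) differs from a linear function by \(o(1)\) as \(t\to+\infty\). So \(Z_1\) contains the accumulation points of this orbit modulo \(G\), and \(Z_1=\tM\).

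Suppose that \(Z_0\) is empty, and let \(p\in\tM\). For \(y,y'\neq\ell(p)\) close to \(\ell(p)\), and \(q\) in a small connected neighborhood of \(p\) in \(H(p)\), the quantity
\[ \frac{h_q(y)}{h_q(y')}=\frac{\sigma(q,h_q(y))}{\sigma(q,h_q(y'))} \]
is real and holomorphic in \(q\). So it does not depend on \(q\). Letting \(y'\to\ell(p)\), we get \(h_q(y)=h_p(y)\). The germ of \(h_q\) is therefore locally constant on each horosphere, hence constant. Lemma \ref{l: affine} then yields a cross-section, contrary to our assumption. So \(Z_0=\tM\).
\end{proof}

\section{Rigidity at the critical exponent}\label{s: rigidity}

\begin{proposition}\label{p: critical}
If \(\alpha=1/m\) and the flow has no global cross-section, then it is of Cannon--Thurston type.
\end{proposition}

\begin{proof}
By Proposition \ref{p: Mobius}, there are a homomorphism \(\varrho:G\to\mathrm{Isom}(\Hy^{m+1})\) and an equivariant developing map \(\xi:\tM\to\Sp^m\), constant on unstable leaves. On a horosphere \(H\), the map \(\xi\) is the composition of \(z_H\) with a M\"obius transformation. So it identifies the space of orbits of a stable leaf \(x\) with the complement of a single point \(\Omega(x)\in\Sp^m\). The map \((\ell,\xi)\) is open, and its image is the complement of the graph of \(\Omega\). This graph is therefore closed, and the equivariant map \(\Omega:L\to\Sp^m\) is continuous.

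\claim{1}{There is an equivariant homeomorphism \((\ell,a):\tM\to L\times\Hy^{m+1}\) sending the orbits in the leaf \(x\) to the geodesics directed towards \(\Omega(x)\). In particular \(L\) is homeomorphic to \(\R\).}

Choose a continuous \(G\)-invariant family of norms \(\|\cdot\|_p\) on \(T_{\xi(p)}\Sp^m\), proportional to the round one. By compactness and Lemma \ref{l: holonomy}(b), they are uniformly comparable with the norms given by the coordinates \(z_H\). So \(\|\cdot\|_{\psi_tp}\asymp e^{-t/m}\|\cdot\|_p\). After averaging as in section \ref{s: expanding}, these norms decrease strictly from \(\infty\) to \(0\) along each orbit. So do the visual norms on \(T_{\xi(p)}\Sp^m\), seen from a point moving on the geodesic from \(\xi(p)\) to \(\Omega(\ell(p))\). Let \(a(p)\) be the point of this geodesic whose visual norm is \(\|\cdot\|_p\). The map \((\ell,a)\) is an equivariant continuous bijection, and it is open by invariance of domain. As \(\tM\) is Hausdorff, so is \(L\).

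\claim{2}{The group \(\Gamma=\varrho(G)\) fixes no point of \(\Sp^m\).}

Suppose that it fixes \(\infty\). By (V1), the closed invariant set \(\Omega^{-1}(\infty)\) is empty or equal to \(L\). In the first case, \(\xi^{-1}(\infty)\) is a non empty, proper, closed and invariant union of unstable leaves, which contradicts (V1). In the second case, Lemma \ref{l: section} applies to the logarithm of the height of \(a(p)\) in the upper half-space, and gives a cross-section.

\claim{3}{The group \(\Gamma\) is a uniform lattice.}

We adapt the commutator argument used for Riemannian flows \cite{Carriere, Epstein}. By Claim 1, \(\Gamma\) acts cocompactly on \(\Hy^{m+1}\). A group of isometries that has no fixed point at infinity and no proper invariant totally geodesic subspace is discrete, or else its closure contains the identity component of \(\mathrm{Isom}(\Hy^{m+1})\), see \cite{CG}. Assume that we are in the second case. The same is then true for the image of the subgroup \(G^+\) preserving the orientation of \(L\).

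Fix \(o\in\Hy^{m+1}\), and parametrize \(L\) by arc length for the norms \(|\cdot|_{(x,o)}\). By cocompactness this identifies \(L\) with \(\R\), and the ratio \(|\cdot|_{(x,a)}/|\cdot|_{(x,o)}\) tends to \(1\) as \(a\to o\), uniformly in \(x\). Given \(\varepsilon>0\), there is thus a neighborhood \(W\) of the identity such that \(|Dg-1|\leq\varepsilon\) on \(\R\) whenever \(g\in G^+\) and \(\varrho(g)\in W\). For \(\varepsilon\) small, two such elements satisfy
\[ |[f,g](0)|\leq\tfrac12\big(|f(0)|+|g(0)|\big),\qquad\text{where }[f,g]=fgf^{-1}g^{-1}. \]

Choose \(f,g_0\in G^+\) with images very close to the identity, such that \(\varrho(f)\) is loxodromic and \(\varrho(g_0)\) does not preserve its axis \(A\). Set \(g_{k+1}=[f,g_k]\). Then \(\varrho(g_k)\) stays in \(W\) and tends to the identity, while \(g_k(0)\) remains bounded. Since \(G\) acts properly on \(L\times\Hy^{m+1}\), the \(g_k\) lie in a finite set. So \(\varrho(g_k)=1\) for large \(k\). But if \(\varrho(g_{k+1})\) preserves \(A\), so does the loxodromic element \(\varrho(g_kf^{-1}g_k^{-1})\), whose axis is \(\varrho(g_k)A\), and hence \(\varrho(g_k)\) preserves \(A\). By descending induction \(\varrho(g_0)\) preserves \(A\), a contradiction.

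\vspace{0.2cm}

As \(\Gamma\) is discrete, the line \(L\times\{o\}\) has a closed image in \(M\). The kernel of \(\varrho\) therefore acts cocompactly on \(L\). It also acts freely and properly, so the quotient is a circle on which \(\Gamma\) acts. The map \(\Omega\) descends to this circle. Its image is a compact \(\Gamma\)-invariant subset of \(\Sp^m\), so it is the whole sphere.
\end{proof}

Conversely, the flows of Cannon--Thurston type do reach the critical exponent.

\begin{proposition}\label{p: converse}
An Anosov flow of Cannon--Thurston type has an expanding transverse structure of class \(C^{1+1/m}\).
\end{proposition}

\begin{proof}
We first bound the cardinality of the fibers of \(\Omega\), as in \cite{Deroin}. Let \(x_1,\ldots,x_k\) be distinct points of \(\Omega^{-1}(\zeta)\), and let \(a_t\) be a geodesic ray tending to \(\zeta\). Each \((x_i,a_t)\) is a forward orbit. So the strong unstable segment of a fixed small length centered at \((x_i,a_t)\) projects to an arc of \(\Sp^1\) that shrinks to \(x_i\). For large \(t\) these arcs are disjoint. An element of \(\Gamma\) that brings \(a_t\) into a fixed compact set sends them to disjoint arcs of length at least \(c\). Hence \(k\leq C\).

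For \(a\in\Hy^{m+1}\), let \(\nu_a\) be the visual measure on \(\Sp^m\), and define on \(\Sp^1\) the finite measure
\[ \mu_a(E)=\int\#\big(E\cap\Omega^{-1}(\zeta)\big)\,d\nu_a(\zeta). \]
It has no atoms, and it has full support by (V1). Parametrize the circle by \(\mu_o\), for a base point \(o\). An element \(\gamma\in\Gamma\) is then of class \(C^1\), and the modulus of its derivative is the composition of \(\Omega\) with the Jacobian of \(\gamma\) on \(\Sp^m\). The densities \(d\mu_a/d\mu_o\) form an invariant family of norms, which grow like \(e^{mt}\) along the orbits. So the structure is expanding, and it remains to prove that \(\Omega\) is \(1/m\)-H\"older.

By cocompactness, there is \(\varepsilon>0\) such that, for any arc \(J\) with \(\mu_a(J)\leq\varepsilon\), the set \(\Omega(J)\) has visual diameter at most \(1\) from \(a\). Let \(\mu_o(J)<\varepsilon\), and let \(a_t\) be the ray from \(o\) to a point of \(\Omega(J)\). As long as \(\mu_{a_t}(J)\leq\varepsilon\), the derivative of \(\log\mu_{a_t}(J)\) lies between \(m\cos1\) and \(m\). So \(\mu_{a_t}(J)=\varepsilon\) at some time \(t\), and then
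\[ \mathrm{diam}\,\Omega(J)\leq Ce^{-t},\qquad \mu_o(J)\geq\varepsilon e^{-mt}. \]
This gives \(\mathrm{diam}\,\Omega(J)\leq C\mu_o(J)^{1/m}\).
\end{proof}

\begin{corollary}\label{c: classification}
Consider a smooth codimension one Anosov flow on a closed connected manifold of dimension \(n\geq4\).
\begin{enumerate}
\item If it has an expanding transverse structure of class \(C^{1+\alpha}\) with \(\alpha>1/(n-2)\), for instance if its codimension one foliation is of that class, then it has a global cross-section. It is then orbit equivalent to the suspension of a hyperbolic automorphism of a torus.
\item If it has no global cross-section, then it has an expanding transverse structure of class \(C^{1+1/(n-2)}\) if and only if it is of Cannon--Thurston type.
\end{enumerate}
\end{corollary}

\begin{proof}
The first assertion is Corollary \ref{c: supercritical} together with \cite{Franks, Newhouse}. The second one is the combination of Propositions \ref{p: critical} and \ref{p: converse}.
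\end{proof}

\end{document}
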